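\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{theorem}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\frakd}{\mathfrak{d}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\slie}{\mathfrak{sl}}
\newcommand{\eps}{\epsilon}
\newcommand{\ur}{\mathrm{ur}}
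\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{An analogue of Serre's modularity conjecture for $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a smooth, geometrically connected affine curve $X$ over a finite field $k$ of characteristic $p$. The $p$-adic representations of $\pi_1(X)$ are the same thing as unit-root convergent $F$-isocrystals on $X$ \cite{crew}, and they vary in families of infinite dimension. Those of arithmetic interest are the \emph{unit roots} of irreducible overconvergent $F$-isocrystals, that is, the slope $0$ steps of their slope filtrations. Through the Langlands correspondence \cite{abe,lafforgue} these come from cusp forms, and up to constant twists there are countably many of them. It is not understood how they sit among all representations. Wan \cite{wan} and Kramer-Miller \cite{kramer-miller} study the asymptotic regularity of their ramification, and Grubb, Kedlaya, and Upton ask whether they can be recognized from restrictions to curves or from Frobenius eigenvalues \cite[Questions~10.4, 10.6]{gku}. In this paper we determine what they look like modulo a power of $p$.

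For a prime $\ell\neq p$, the corresponding problem is the function field form of Serre's conjecture: a mod $\ell$ representation of rank $n$ should come from a cusp form on $\GL_n$. This is known under various hypotheses by work of de Jong \cite{dejong}, B\"ockle--Khare \cite{boeckle-khare}, and Fakhruddin--Khare--Patrikis \cite{fkp2}. For $\ell=p$ the rank has to grow, because an overconvergent $F$-isocrystal which equals its own unit root has finite local monodromy \cite{tsuzuki-finite}.

Our main result (Theorem~\ref{T:main}) is that the rank only has to grow by one. Let $\frako$ be the ring of integers of a finite extension $L$ of $\QQ_p$, with uniformizer $\varpi$. Then \emph{every representation $\pi_1(X)\to\GL_n(\frako/\varpi^m)$ lifts to a representation $\pi_1(X)\to\GL_n(\frako)$ which, on a dense open subset of $X$, is the unit root of an absolutely irreducible overconvergent $F$-isocrystal of rank $n+1$.} There is no hypothesis on $p$, $n$, $m$, the image, or the ramification, and neither the function field nor the coefficient field is extended. The essential point is that the rank of the isocrystal is the smallest possible, however large $m$ is. It follows that every such representation is congruent modulo $\varpi^m$ to a cusp form on $\GL_{n+1}$ (Corollary~\ref{C:automorphic}), and that every character with values in $(\ZZ/p^m)^\times$ occurs in the torsion of an abelian variety of $\GL_2$-type (Corollary~\ref{C:abelian}). We also answer the two questions from \cite{gku} in the negative (Theorem~\ref{T:counter}).

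The isocrystal is built as an extension of a rank one object of slope $1$ by the desired unit root, and the difficulty is to make this extension overconvergent. As in the method of Ramakrishna \cite{ramakrishna}, we gain freedom by allowing unipotent monodromy at auxiliary points. As in \cite{fkp1}, we remove obstructions only up to bounded torsion, which avoids conditions on the residual image. Here, however, the local deformation spaces have infinite dimension. We control them with the operator $\psi$ of Dwork and Fontaine, whose fixed points compute homology much as in \cite{cherbonnier-colmez}. This turns overconvergence into an equation in the homology of $\pi_1(X)$, which still makes sense when the Frobenius elements of the auxiliary points are replaced by arbitrary group elements. We call these \emph{virtual punctures}. An index calculation yields a nondegenerate solution with virtual punctures, and the Chebotarev density theorem and Hensel's lemma then yield an actual one.

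\section{Chains on the fundamental group}

We begin with the homological language in which the gluing problem will be stated.

\begin{notation}
Let $\overline X$ be the smooth compactification of $X$ and $K$ its function field. Put $S:=\overline X\setminus X$ and $\Pi:=\pi_1(X)$. For a closed point $x$ of $\overline X$, let $K_x$ be the completion, $k_x$ the residue field, and $G_x$ the absolute Galois group of $K_x$, with a chosen map to $\Pi$. Let $\kappa$ be the residue field of $\frako$. Fix $n\geq1$ and put $h:=n+1$. Representations and cochains are continuous.

$F$-isocrystals are taken with respect to the $p$-power Frobenius and have coefficients in $L$; the object $L(-1)$ has slope $1$. A \emph{coefficient ring} is a local $\frako$-algebra with residue field $\kappa$ which is finitely generated as an $\frako$-module. It is \emph{finite} if it has finite cardinality. A \emph{small extension} is a surjection of finite coefficient rings with kernel of length one. A bar denotes reduction to $\kappa$, a subscript $L$ denotes $\otimes_\frako L$, and $\eps^2=0$.

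The \emph{index} of a complex of vector spaces $A^0\to A^1\to A^2$ with finite-dimensional cohomology is $\dim H^1-\dim H^0-\dim H^2$. For a single map we take $A^0=0$.
\end{notation}

\begin{defn}
Let $G$ be $\Pi$ or some $G_x$. Both $X$ and $K_x$ have $p$-cohomological dimension at most one \cite[Exp.~X, Th\'eor\`eme~5.1]{sga4}, so the cocycle functor $Z^1(G,-)$ is exact on finite $p$-primary $G$-modules. For such a module $V$, write $*$ for Pontryagin duality and put
\[
C_1(G,V):=Z^1(G,V^*)^*,\qquad H_1(G,V):=H^1(G,V^*)^*.
\]
These groups are profinite, $C_1(G,-)$ is exact, and there is an exact sequence
\[
0\to H_1(G,V)\to C_1(G,V)\xrightarrow{\frakd}V\to V_G\to0.
\]
For $\gamma\in G$ and $w\in V$, let $[\gamma,w]\in C_1(G,V)$ be the functional $c\mapsto c(\gamma)(w)$. These symbols are continuous in $\gamma$, generate a dense subgroup, and satisfy
\[
\frakd[\gamma,w]=\gamma^{-1}w-w,\qquad[\gamma\gamma',w]=[\gamma,w]+[\gamma',\gamma^{-1}w].
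\]
We extend these definitions to finitely generated $\frako$-modules by inverse limits. If $V$ is free over $\frako$, then $C_1(G,V)$ is $\varpi$-adically complete and torsion-free, with reduction $C_1(G,\overline V)$.
\end{defn}

\begin{lemma}\label{L:global}
Let $V$ be a finite $\frako[\Pi]$-module.
\begin{enumerate}
\item[(a)] The maps $H^1(\Pi,V)\to\bigoplus_{v\in S}H^1(G_v,V)$ and $\bigoplus_{v\in S}H_1(G_v,V)\to H_1(\Pi,V)$ have finite kernel and cokernel. In particular, the second map is open.
\item[(b)] If $\varpi V=0$, then $Z^1(\Pi,V)\to\bigoplus_{v\in S}Z^1(G_v,V)$ has index $(1-|S|)\dim V$, and $\bigoplus_{v\in S}C_1(G_v,V)\to C_1(\Pi,V)$ has index $(|S|-1)\dim V$.
\item[(c)] If $\gamma_1,\dots,\gamma_s$ are Frobenius elements at distinct closed points of $X$ and act trivially on $V$, then the evaluation map $Z^1(\Pi,V)\to V^s$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
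The fiber of $R\Gamma(X,V)\to\bigoplus_v R\Gamma(K_v,V)$ is $R\Gamma_c(X,V)$. This is also the fiber of Frobenius minus $1$ on $R\Gamma_c(X_{\overline k},V)$, which has finite cohomology. Hence $R\Gamma_c(X,V)$ has finite cohomology and Euler characteristic zero. Since $R\Gamma(X,V)$ and $R\Gamma(K_v,V)$ are computed by the complexes $V\to Z^1$, we get (a) and (b), the homological statements following by duality. For (c), use $H^2(X,j_!V)=0$, where $j$ is the inclusion of the complement of the given points.
\end{proof}

\section{Local crystals}

We next attach a representation and a homology class to a crystal on a formal disc. Fix once and for all a function $t\in K$ which is a uniformizer at every point of $S$. In this section and the next two, we work at one point $v\in S$.

\begin{notation}\label{N:local}
Put $\frakS:=W(k_v)\llbracket t\rrbracket$. Let $\calO$ be the $p$-adic completion of $\frakS[t^{-1}]$ and $\calO^\ur$ its completed maximal unramified extension. These rings carry the Frobenius lift $\sigma$ with $\sigma(t)=t^p$ and the derivation $\partial:=t\frac{d}{dt}$. A subscript $R$ on them denotes $\otimes_{\ZZ_p}R$.

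The functor $\DD(V):=(V\otimes_{\ZZ_p}\calO^\ur)^{G_v}$ is an equivalence from representations of $G_v$ to \'etale $\varphi$-modules over $\calO$ \cite{fontaine}, and $H^1(G_v,V)=\DD(V)/(\varphi-1)$. Define $\psi$ on $\DD(V)$ by $\psi(\sum_{i=0}^{p-1}t^i\varphi(d_i)):=d_0$. Then
\[
\partial\varphi=p\varphi\partial,\qquad\psi\varphi=1,\qquad\psi\partial=p\partial\psi.
\]
Since $\partial(t^i\varphi(d))=t^i\varphi((i+p\partial)d)$, the operator $\partial$ is a topological automorphism of $\ker\psi$.

For $V$ finite, the pairing $\tr_{W(k_v)/\ZZ_p}\res(\langle d,d'\rangle\,dt/t)$ puts $\DD(V)$ and $\DD(V^*)$ in Pontryagin duality and makes $\psi$ adjoint to $\varphi$. Consequently
\begin{equation}\label{eq:duality}
\DD(V)^{\psi=1}=H_1(G_v,V),
\end{equation}
and this passes to inverse limits. If $V\neq0$ is killed by $p$, this group is infinite: it contains $\sum_{i\geq0}\varphi^i(d)$ for every $t$-adically small $d\in\ker\psi$. Hence for $V\neq0$ free over $\frako$, both $C_1(G_v,V)$ and $H_1(G_v,V)$ have infinite rank.

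For a lattice $\Lambda$ in an \'etale $\varphi$-module over $\calO_\kappa$, we write $\varphi^*\Lambda:=\bigoplus_{i=0}^{p-1}t^i\varphi(\Lambda)$ for the lattice spanned by $\varphi(\Lambda)$.
\end{notation}

\begin{defn}
For a coefficient ring $R$ and a representation $\rho$ with values in $\GL_n(R)$, put
\[
V=V(\rho):=\rho\otimes\det\rho=\Hom(\det\rho^{-1},\rho),
\]
with underlying module $R^n$. Given $\xi,\omega\in\DD(V)$ with $\partial\xi=(\varphi-1)\omega$, let $E(\xi,\omega)$ be the module $\DD(\rho)\oplus\DD(\det\rho^{-1})$ with the compatible Frobenius and connection
\[
\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}\varphi&0\\0&p\varphi\end{pmatrix},\qquad
\begin{pmatrix}\partial&\omega\\0&\partial\end{pmatrix}.
\]
For $q\in\DD(V)^{\psi=1}$, let $\xi(q)$ be the unique element of $\ker\psi$ with $\partial\xi(q)=(\varphi-1)q$, and put $E(q):=E(\xi(q),q)$.
\end{defn}

\begin{lemma}\label{L:normal form}
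The limit $q:=\lim_j\psi^j\omega\in\DD(V)^{\psi=1}$ exists and is unchanged by adding an element of $\partial\DD(V)$ to $\omega$. Moreover $E(\xi,\omega)\cong E(q)$.
\end{lemma}
\begin{proof}
We have $\omega-\psi\omega=p\partial\psi\xi$ and $\psi^j\partial=p^j\partial\psi^j$, which gives the first assertion. Changing the splitting by $pd$ replaces $(\xi,\omega)$ with $(\xi+(\varphi-p)d,\omega+p\partial d)$. For $d=-\sum_{j\geq1}p^{j-1}\psi^j\xi$, the new pair satisfies $\psi\xi=0$ and hence $\psi\omega=\omega$.
\end{proof}

\begin{defn}\label{D:local datum}
Write $h\times h$ matrices in blocks of sizes $n$ and $1$. Let $g\in\SL_h(\frakS_R)$ satisfy $g_{11}\in\GL_n(\calO_R)$. Let $M_g$ be $\frakS_R^h$ with $\varphi:=g\diag(1,\dots,1,p)\sigma$. By $t$-adic iteration, there is a unique $N\in tM_h(\frakS_R)$ with
\begin{equation}\label{eq:connection}
N=g\,\sigma\begin{pmatrix}pN_{11}&N_{12}\\p^2N_{21}&pN_{22}\end{pmatrix}g^{-1}-\partial(g)g^{-1}.
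\end{equation}
Then $\partial+N$ defines a connection on $M_g$ which has no pole and is compatible with $\varphi$.

By $p$-adic iteration, there is a unique row vector $z$ over $\calO_R$ with
$z=(g_{21}+pg_{22}\sigma z)(g_{11}+pg_{12}\sigma z)^{-1}$. Put $u:=g_{11}+pg_{12}\sigma z$ and $U:=\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$. In the basis given by $U$, the matrix $g$ becomes
\[
g':=U^{-1}g\begin{pmatrix}1&0\\p\sigma z&1\end{pmatrix}
=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\begin{pmatrix}u&0\\0&\det u^{-1}\end{pmatrix}
\]
for some $\xi$. The matrix $N':=U^{-1}NU+U^{-1}\partial U$ satisfies \eqref{eq:connection} with $g'$ in place of $g$, which forces $N'_{21}=0$. Put $\omega:=N'_{12}$.

A \emph{local datum} over $R$ is a pair $y=(g,P)$ with $g$ as above, $P\in\GL_n(\calO^\ur_R)$, and $u\sigma(P)=P$. It determines $\rho:G_v\to\GL_n(R)$ by $\gamma(P)=P\rho(\gamma)$, and $P$ identifies $(\calO_R^n,u\sigma)$ with $\DD(\rho)$. The remaining blocks of the equation for $N'$ say that $M_g\otimes\calO=E(\xi,\omega)$. Let
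\[
q(y):=\lim_j\psi^j\omega\in H_1(G_v,V).
\]
All of this is functorial in $R$. We call $y$ \emph{nilpotent} if $\varphi$ is nilpotent on $M_{\overline g}/t$.
\end{defn}

\begin{lemma}\label{L:operations}
Let $y=(g,P)$ be a local datum over a finite coefficient ring $R$.
\begin{enumerate}
\item[(a)] The \emph{twist} $\sigma y:=(\sigma g,\sigma P)$ has the same representation as $y$, and $q(\sigma y)=pq(y)$.
\item[(b)] There is an open submodule $H(y)\subseteq H_1(G_v,V)$, depending only on $z$ and $P$, such that for each $\eta\in H(y)$ there is a local datum $y'$ with the same $z$, $u$, $P$, and $g\bmod t$, and with $q(y')=q(y)+\eta$. We call $y'$ the \emph{shift} of $y$ by $\eta$.
\item[(c)] If $R\to R/(r)$ is a small extension, then $rH(\overline y)\subseteq H(y)$, and shifts by these elements do not change $y$ modulo $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Twisting replaces $z,u,N$ with $\sigma z,\sigma u,p\sigma N$. It replaces the basis of $\DD(\rho)$ with its image under $\varphi$, and hence $\omega\in\DD(V)$ with $p\varphi(\omega)$. This gives (a).

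For $d\in\DD(V)$, put $\widehat d:=U\left(\begin{smallmatrix}0&d\\0&0\end{smallmatrix}\right)U^{-1}$. Call $d$ \emph{small} if $\widehat d\in tM_h(\frakS_R)$; this is an open condition. Suppose that $\xi',\eta$ are small and $\partial\xi'=(\varphi-1)\eta$. The matrix $(1+\widehat{\xi'})g$ has the same $z$ and $u$ as $g$. Its connection matrix is $N+\widehat\eta$, as one sees by checking \eqref{eq:connection} in the basis $U$. Thus
\begin{equation}\label{eq:shift}
g\mapsto(1+\widehat{\xi'})g\quad\text{has the effect}\quad(\xi,\omega)\mapsto(\xi+\xi',\omega+\eta).
\end{equation}
We obtain (b) and (c) by letting $H(y)$ be the set of $\eta\in\DD(V)^{\psi=1}$ for which $\eta$ and $\xi(\eta)$ are small.
\end{proof}

\begin{defn}\label{D:tangent}
For $y$ over $R\in\{\frako,\kappa\}$, let $\calT(y)$ be the $R$-module of local data $y_\eps$ over $R[\eps]$ lifting $y$. Writing $\rho_\eps=(1+\eps\delta)\rho$ defines a map
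\[
\alpha:\calT(y)\to Z^1(G_v,\ad\rho),\qquad y_\eps\mapsto\delta.
\]
Because $\varphi-1$ is surjective over $\calO^\ur$, local data lift along small extensions, and the lifts form a torsor under $\calT(\overline y)$. For the same reason, if $R=\frako$ then $\calT(y)$ is complete and torsion-free with reduction $\calT(\overline y)$.

Over $\kappa$, the image of $\alpha$ contains the coboundaries; let $I(\overline y)$ be its image in $H^1(G_v,\ad\overline\rho)$. In characteristic $p$ we have $u=g_{11}$, and the first-order variation of $g_{11}$ is an arbitrary element of $M_n(\frakS_\kappa)$. So if $\Lambda\subset\DD(\overline\rho)$ is the lattice spanned by the given basis, then
\begin{equation}\label{eq:I}
I(\overline y)=\im\bigl(\Hom(\varphi^*\Lambda,\Lambda)\to\End(\DD(\overline\rho))/(\varphi-1)\bigr).
\end{equation}
This group is finite. It is unchanged by shifts and can only increase under twists.
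\end{defn}

\begin{defn}\label{D:gauge}
For an $h\times h$ matrix $A$, put
\[
j(A):=\begin{pmatrix}A_{11}&pA_{12}\\A_{21}&A_{22}\end{pmatrix},\qquad
j'(A):=\sigma\begin{pmatrix}A_{11}&A_{12}\\pA_{21}&A_{22}\end{pmatrix}.
\]
Let $y$ be a local datum over $\frako$ and let $A\in\slie_h(\frakS_\frako)$. Changing the basis of $M_g[\eps]$ by $1+\eps j(A)$ replaces $g$ with $(1-\eps j(A))g(1+\eps j'(A))$. Transporting $P$ as well, we obtain the \emph{gauge map} $\theta:\slie_h(\frakS_\frako)\to\calT(y)$. Along $\theta(A)$ the representation is constant, and so is $q$ by Lemma~\ref{L:normal form}. We also write $\theta$ for the reduction of this map to $\kappa$.
\end{defn}

\section{Local existence and local rigidity}

We show that every local representation over $\frako/\varpi^m$ comes from a local datum, and that to first order the representation determines the crystal up to isogeny.

\begin{lemma}\label{L:local existence}
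Let $\rho:G_v\to\GL_n(\frako/\varpi^m)$ be a representation and let $\Sigma\subset H^1(G_v,\ad\overline\rho)$ be a finite set. Then there is a nilpotent local datum $y$ with representation $\rho$ such that $q(y)=0$ and $\Sigma\subseteq I(\overline y)$.
\end{lemma}
\begin{proof}
We first work over $\kappa$, with $\DD:=\DD(\overline\rho)$. There is $e\in\DD$ such that $e,\varphi e,\dots,\varphi^{n-1}e$ is a basis. Indeed, over a separable closure of $K_v$, each component of the relevant determinant is a polynomial in the coordinates of $e$ whose $n!$ monomials are distinct, and $K_v$ is infinite. Let $\Lambda_0$ be the lattice spanned by this basis.

Put $e_i:=\varphi^{i-1}(t^de)$, and let $\Lambda$ be spanned by $e_1,\dots,e_n$. For $d$ large, $\varphi(e_n)=\sum_{i=1}^n c_ie_i$ with $c_i\in t\frakS_\kappa$. In terms of the standard basis $b_1,\dots,b_h$, define $\overline g$ by
\[
\overline gb_i=b_{i+1}\ \ (i<n),\qquad\overline gb_n=b_h+\sum_{i=1}^nc_ib_i,\qquad\overline gb_h=(-1)^nb_1.
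\]
This gives a nilpotent local datum $\overline y$ with representation $\overline\rho$.

We claim that for $d$ large, the groups $I(\sigma^b\overline y)$ exhaust $H^1(G_v,\ad\overline\rho)$ as $b\to\infty$. Put $J:=\Hom(\varphi^*\Lambda,\Lambda)$, so that $I(\sigma^b\overline y)$ is the image of $(\varphi^*)^bJ$. Let $f\in\DD^\vee$ vanish on $\varphi e,\dots,\varphi^{n-1}e$ and take the value $1$ on $\varphi^ne$. Pairing with $\varphi^ne,\dots,\varphi^{2n-1}e$ shows that $f,\varphi f,\dots,\varphi^{n-1}f$ is a basis of $\DD^\vee$. Now $J$ contains $t^{d(p^i-p^n)}\varphi^ie\otimes f$ for $0\leq i<n$, so it contains $t^{-d}\Lambda_0\otimes f$. Therefore
\[
\sum_{i=0}^{n-1}(\varphi^*)^iJ\supseteq t^{-d}J_0,\qquad J_0:=\sum_{i=0}^{n-1}(\varphi^*)^i\Lambda_0\otimes\varphi^if,
\]
and $J_0$ is a lattice in $\End(\DD)$ independent of $d$. Hence $I(\sigma^{b+n-1}\overline y)$ contains the image of $(\varphi^*)^b(t^{-d}J_0)$. For $d$ large we have $\varphi^*(t^{-d}J_0)\supseteq t^{-d-1}J_0$, so these lattices exhaust $\End(\DD)$. This proves the claim.

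Suppose now that some twist of $\overline y$ lifts to a datum realizing $\rho$ modulo $\varpi^i$, where $i<m$. Lift it arbitrarily modulo $\varpi^{i+1}$. The resulting representation differs from $\rho$ by a cocycle, and twisting does not change this cocycle. After enough twists the cocycle lies in the image of $\alpha$, and we can correct the lift. By induction we realize $\rho$. Further twists ensure that $\Sigma\subseteq I(\overline y)$ and, by Lemma~\ref{L:operations}(a), that $q(y)=0$.
\end{proof}

The next statement is a first-order local case of the minimal slope theorem of Tsuzuki \cite{tsuzuki-minimal} and D'Addezio \cite{daddezio}. We give a direct proof.

\begin{lemma}\label{L:rigidity}
Let $y=(g,P)$ be a nilpotent local datum over $\frako$. Then the kernel of $\alpha$ on $\calT(y)_L$ is spanned by the image of $\theta$ and the vector $(g,(1+\eps)P)$. Along the latter, $q$ is multiplied by $1-(n+1)\eps$.
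\end{lemma}
\begin{proof}
We first check that $M:=M_g[p^{-1}]$ has no nonzero proper submodule stable under $\varphi$ and the connection. Such a submodule is a direct summand, since the quotient carries a connection. The generic slopes of $M$ are $0,\dots,0,1$, so either the submodule or the quotient has all generic slopes zero. The determinant of $\varphi$ on it is a unit of $\frakS_\frako[p^{-1}]$, so its slopes at $t=0$ also sum to zero. But these slopes are positive by nilpotence.

For a local datum over $R\in\{\frako,\frako[\eps]\}$, restriction of linear forms gives a surjection $r:M_g^\vee\otimes\calO\to\DD(\rho^\vee)$. Let $\psi$ act on the source as the adjoint of $\varphi$; on row vectors this is $f\mapsto\psi(fg\diag(1,\dots,1,p))$, with $\psi$ applied entrywise. It commutes with $r$ and is divisible by $p$ on $\ker r$. Hence each element of $\DD(\rho^\vee)^{\psi=1}$ lifts to a $\psi$-fixed vector. Modulo any power of $p$, the operator $\psi$ takes a vector with a pole of order $a$ to one with a pole of order at most $a/p$, so a fixed vector has no pole. Thus
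\begin{equation}\label{eq:contains}
\DD(\rho^\vee)^{\psi=1}\subseteq r(M_g^\vee).
\end{equation}

Now suppose that $\alpha(g_\eps,P_\eps)=0$. By the first paragraph, $r$ is injective on $M^\vee$. So it embeds both $M_{g_\eps}^\vee[p^{-1}]$ and $M^\vee[\eps]$ in $\DD(\rho^\vee)[\eps][p^{-1}]$. Their intersection is stable under $\varphi$ and the connection, and is nonzero modulo $\eps$ by \eqref{eq:contains}. It therefore surjects onto $M^\vee$, and the two modules coincide. Dualizing, we find that $(g_\eps,P_\eps)$ arises from $(g,P)$ by a change of basis $1+\eps j(A)$ with $A\in M_h(\frakS_\frako[p^{-1}])$. As $\det g_\eps=1$, the trace of $A$ is fixed by $\sigma$ and so lies in $L$. Thus $A$ is a traceless matrix plus a scalar in $L$, which proves the first assertion. The second holds because scalars act on $V$ through their $(n+1)$-st powers.
\end{proof}

\section{A local index calculation}

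The following count is what makes the number of equations in the global problem equal to the number of unknowns. Let $y$ be a local datum over $\kappa$ and put $\calT^0:=\ker(\alpha)\subseteq\calT(y)$. Define $\beta:\calT^0\to H_1(G_v,V)$ by $q(y_\eps)=q(y)+\eps\beta(y_\eps)$.

\begin{lemma}\label{L:local index}
The complex $\slie_h(\frakS_\kappa)\xrightarrow{\theta}\calT^0\xrightarrow{\beta}C_1(G_v,V)$ has finite-dimensional cohomology, and its index is $n^2-n-\dim\im\alpha$.
\end{lemma}
\begin{proof}
Put $\fraks:=\slie_h(\frakS_\kappa)$, $\DD:=\DD(V)$, and $H:=\DD^{\psi=1}$.

We first pass to the basis $U$. Write a tangent vector as $g_\eps=U(1+\eps Y)g'$ and $P_\eps=(1+\eps Z)P$. The conditions are $Y\in U^{-1}\fraks U$ and $Y_{11}=(1-\varphi)Z$, and the vector lies in $\calT^0$ if and only if $Z$ is $G_v$-invariant. So $\calT^0$ is the inverse image of $U^{-1}\fraks U$ in
\[
\mathcal E:=\{(Y,Z)\in\slie_h(\calO_\kappa)\times\End(\DD(\rho)):Y_{11}=(1-\varphi)Z\}.
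\]
In the source of $\theta$, make the substitution $A_{21}\mapsto A_{21}-zA_{11}+A_{22}z$, which carries $\fraks$ to a lattice $\fraks'$. The gauge map becomes
\[
\theta(A)=(g'j'(A)g'^{-1}-j(A),\,-A_{11}),
\]
a formula which makes sense on all of $\slie_h(\calO_\kappa)$. Write $A=A_-+A_{12}$ with $A_-$ block lower triangular, and identify the upper right block with $\DD$. Then $\Theta(A):=\theta(A_-)+(A_{12},0)$ is a bijection $\slie_h(\calO_\kappa)\to\mathcal E$, and
\begin{equation}\label{eq:gauge}
\theta(A)=\Theta(A_-+\varphi(A_{12})).
\end{equation}

Take $a$ large. The first component of $\Theta(A)$ is $-A_-+A_{12}$ plus a $\sigma$-semilinear function of $A$, so $\Theta(t^a\fraks)$ projects bijectively onto $t^a\fraks$. The lattices $\fraks'$ and $U^{-1}\fraks U$ are images of $\fraks$ under unipotent maps, so they contain $t^a\fraks$ with the same codimension $d$. The projection $\calT^0\to U^{-1}\fraks U$ has kernel $H^0(G_v,\ad\rho)$ and cokernel $I(y)$. Therefore
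\[
\dim\calT^0/\Theta(t^a\fraks)=d+\dim H^0(G_v,\ad\rho)-\dim I(y)=d+n^2-\dim\im\alpha.
\]
Put $\Lambda:=t^a\frakS_\kappa^n\subset\DD$. By \eqref{eq:gauge}, the subcomplex $t^a\fraks\to\Theta(t^a\fraks)\to H$ is quasi-isomorphic to $\Lambda\xrightarrow{\varphi}\Lambda\xrightarrow{\beta}H$. By \eqref{eq:shift} over $\kappa[\eps]$, the last map is $\xi\mapsto-\sum_{i\geq0}\varphi^i\partial\xi$. Since $H$ has codimension $n-\dim V_{G_v}$ in $C_1(G_v,V)$, it remains to prove that
\begin{equation}\label{eq:small index}
\ind(\Lambda\to\Lambda\to H)=-\dim V_{G_v}.
\end{equation}

Put $\Lambda':=\varphi^*\Lambda$, which is contained in $t\Lambda$. The map $\partial$ identifies $\Lambda'/\varphi(\Lambda)$ with $\Lambda'\cap\ker\psi$, and $1-\varphi$ identifies $\Lambda'\cap H$ with the same space. Thus the left side of \eqref{eq:small index} equals $\dim\Lambda/\Lambda'-\dim H/(H\cap\Lambda')$.

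The map $\psi-1:\Lambda'\to\Lambda$ has the right inverse $\sum_{i\geq1}\varphi^i$. So $\psi-1:\DD/\Lambda'\to\DD/\Lambda$ has kernel $H/(H\cap\Lambda')$ and cokernel $\DD/(\psi-1)=V_{G_v}$. On the other hand, let $\Lambda''=t^{-b}\Lambda$ with $b$ large. Then $\psi$ preserves $\Lambda''$ and is locally nilpotent on $\DD/\Lambda''$, so $\psi-1$ is bijective there. Hence the index of $\DD/\Lambda'\to\DD/\Lambda$ is $\dim\Lambda''/\Lambda'-\dim\Lambda''/\Lambda=\dim\Lambda/\Lambda'$. This gives \eqref{eq:small index}.
\end{proof}

\section{Gluing}

We now express the existence of an overconvergent $F$-isocrystal as an equation among chains.

\begin{defn}
A \emph{global datum} over $R$ is a tuple $y=(\rho,(y_v)_{v\in S})$ in which $\rho:\Pi\to\GL_n(R)$ is a representation and $y_v$ is a local datum with representation $\rho|_{G_v}$. Put $V:=V(\rho)$. Let $q_v\in H_1(\Pi,V)$ be the image of $q(y_v)$, and put $q(y):=\sum_vq_v$.

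We call $y$ \emph{admissible} if each $y_v$ is nilpotent and the map
\[
H^1(\Pi,\ad\overline\rho)\oplus\bigoplus_vI(\overline y_v)\to\bigoplus_vH^1(G_v,\ad\overline\rho)
\]
is surjective. Shifting the $y_v$ preserves admissibility. An admissible datum lifts along any small extension: lift $\rho$ and the $y_v$ separately, and use the surjectivity to remove the discrepancy.

Define $\calT(y)$ as in the local case. If $y$ is admissible over $\frako$, then $\calT(y)$ is the kernel of the surjection $Z^1(\Pi,\ad\rho)\oplus\bigoplus_v\calT(y_v)\to\bigoplus_vZ^1(G_v,\ad\rho)$. It is therefore complete and torsion-free, with reduction $\calT(\overline y)$.
\end{defn}

We use two known facts about curves. A convergent $F$-isocrystal is overconvergent if its module over the completed Laurent series ring at each missing point descends to the overconvergent subring \cite[Th\'eor\`eme~1]{matsuda-trihan}. An overconvergent $F$-isocrystal extends across any point where its local monodromy is trivial \cite[Theorem~5.2.1]{kedlaya-semistable}.

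\begin{lemma}\label{L:gluing}
Let $y$ be an admissible global datum over $\frako$. Let $\gamma_1,\dots,\gamma_r\in\Pi$ be Frobenius elements at closed points $x_i$ of $X$, and let $w_i\in V$ be fixed by $\gamma_i$. Suppose that $w_1\neq0$ and
\[
q(y)+\sum_i[\gamma_i,w_i]=0.
\]
Then there exist a nonempty finite set $T\subset X$ and an overconvergent $F$-isocrystal $\calM$ of rank $n+1$ on $\overline X\setminus T$ with the following properties.
\begin{enumerate}
\item[(a)] It is absolutely irreducible, with determinant $L(-1)$.
\item[(b)] On $X\setminus T$ it has slopes $0,\dots,0,1$ and unit root $\rho$.
\item[(c)] Its local monodromy at each point of $T$ is unipotent and nontrivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finite set $S'$ containing $S$ and the $x_i$ such that $t$ defines an \'etale map from $X':=\overline X\setminus S'$ to $\mathbb G_m$. A class in $H^1(X',V^*)$ which is trivial on $G_x$ for all $x\in S'\setminus S$ comes from $H^1(\Pi,V^*)$ and is killed by each $[\gamma_i,w_i]$. It is therefore killed by $\sum_{v\in S}q(y_v)$. By duality, the classes $q(y_v)$ extend to a family $q_x\in H_1(G_x,V)$, indexed by $x\in S'$, whose sum is the zero functional on $H^1(X',V^*)$.

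Let $\calA$ be the $p$-adically complete lift of the coordinate ring of $X'$ which is formally \'etale over $W(k)[t^{\pm1}]$. It embeds in a Cohen ring $\calO_x$ of $K_x$ for each $x\in S'$. Since $t$ is a $p$-basis, the formulas of Notation~\ref{N:local} define compatible operators $\sigma,\partial,\psi$ on these rings, and functors $\DD_\calA,\DD_x$. The identification \eqref{eq:duality} holds at every $x\in S'$. Indeed, $\psi$ is still adjoint to $\varphi$, because $t^i\sigma(f)\,dt/t$ is exact for $0<i<p$ and $\res\circ\,\sigma^*=p\,\sigma\circ\res$.

For any finite $p$-primary $\Pi$-module $V'$, the residue pairing gives a sequence
\[
0\to\DD_\calA(V')\to\bigoplus_{x\in S'}\DD_x(V')\to\DD_\calA(V'^*)^*\to0.
\]
It is a complex by the residue theorem. It is exact by d\'evissage to the case $pV'=0$, where exactness is Serre duality. As $H^1(X',V^*)=\DD_\calA(V^*)/(\varphi-1)$, the family $(q_x)$ comes from a single $q\in\DD_\calA(V)$, necessarily fixed by $\psi$. The formula for $E(q)$ now defines a convergent $F$-isocrystal $\calM$ on $X'$.

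At $v\in S$, Lemma~\ref{L:normal form} shows that $\calM$ descends to $M_{g_v}[p^{-1}]$. At $x\in S'\setminus S$, change coordinates so that the variable and the Frobenius lift are those attached to a uniformizer. By Lemma~\ref{L:normal form}, after rescaling the extension class, $\calM$ is locally $E(q')[p^{-1}]$ for some $\psi$-fixed $q'$. Since $\rho$ is unramified at $x$, the module $\DD_x(V)$ descends to an \'etale $\varphi$-module $\DD^+$ over the power series ring. As $\psi$ divides pole orders by $p$, we have $q'\in\DD^+$ and then $\xi(q')\in\DD^+$. So $\calM$ descends at $x$ to a logarithmic module with nilpotent residue.

It follows that $\calM$ is overconvergent. It extends to $\overline X\setminus T$, where $T\subseteq S'\setminus S$ is the set of points with nonzero residue. This gives (b), (c), and the determinant. If $\calM$ became reducible over an extension of $L$, it would have a nonzero subobject or quotient with all generic slopes zero. This is impossible because all slopes at points of $S$ are positive.

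By (a), $\calM$ is pure \cite{abe,lafforgue}. Since $w_1\neq0$, the geometric Frobenius $F$ at $x_1$ has an eigenvalue $c$ on $\rho$ with $c\det\rho(F)=1$. If $x_1$ were not in $T$, then both $c$ and $|k_{x_1}|c$ would be Frobenius eigenvalues of $\calM$ at $x_1$, contradicting purity. Hence $T$ is nonempty.
\end{proof}

\section{Virtual punctures}

In this section we solve the equation of Lemma~\ref{L:gluing} with arbitrary elements of $\Pi$ in place of Frobenius elements, in such a way that the solution is nondegenerate.

\begin{notation}
Fix $\rho_0:\Pi\to\GL_n(\frako/\varpi^m)$ and an integer $a\geq2$ with $p^a\in\varpi^m\frako$. Put $\Gamma_a:=1+p^aM_n(\frako)$. For a representation $\rho$ over $\frako$ whose image $\Gamma$ contains $\Gamma_a$, put $\Delta:=\ker\rho$ and choose $\tau\in\Pi$ with $\rho(\tau)=1+p^a$. Then $\tau$ acts on $V$ by $\zeta:=(1+p^a)^{n+1}$. Let $e$ be the first standard basis vector of $V$.
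\end{notation}

\begin{lemma}\label{L:cycles}
Let $V'$ be a finite free $\frako$-module with an action of $\Gamma$, and let $e'\in V'$. Suppose that $p^cV'$ is contained in both $(\tau-1)V'$ and $\ZZ_p[\Gamma]e'$. Then the image of the homomorphism $\Delta\to H_1(\Pi,V')$, $\nu\mapsto[\nu,e']$, contains $p^{2c}H_1(\Pi,V')$.
\end{lemma}
\begin{proof}
The image is closed. It contains $[\nu,w]$ for all $w\in p^cV'$, because $[\gamma\nu\gamma^{-1},e']=[\nu,\gamma^{-1}e']$. So if $f\in H^1(\Pi,V'^*)$ is orthogonal to the image, then $p^cf$ is inflated from $H^1(\Gamma,V'^*)$. As $\tau$ is central in $\Gamma$, this group is killed by $\tau-1$, and hence by $p^c$. The claim follows by duality.
\end{proof}

\begin{lemma}\label{L:start}
There is an admissible global datum $y$ over $\frako$ with the following properties.
\begin{enumerate}
\item[(a)] Its representation $\rho$ lifts $\rho_0$, and every representation congruent to $\rho$ modulo $p^{a+1}$ has image containing $\Gamma_a$.
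\item[(b)] The classes $q_v$ are linearly independent in $H_1(\Pi,V)_L$.
\item[(c)] There is $\gamma_0\in\Pi$ such that $\rho(\gamma_0)$ is diagonal, the fixed space of $\gamma_0$ in $V_L$ is $Le$, and $q(y)+[\gamma_0,e]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift $\rho_0$ modulo $p^a$. Infinitely many closed points have trivial Frobenius in this lift. By Lemma~\ref{L:global}(c), we can lift modulo $p^{a+1}$ so that the image contains $\Gamma_a/\Gamma_{a+1}$. Taking $p$-th powers shows that every further lift has image containing $\Gamma_a$.

The orbit of $e$ under $\Gamma_a$ spans $V_L$ over $\QQ_p$. So Lemma~\ref{L:cycles} applies to $(V,e)$ with a constant $c$ independent of the further lift. Choose $i\geq\max(2c,a+1)$ and lift modulo $p^i$. By Lemma~\ref{L:global}(a) and Lemma~\ref{L:local existence}, this lift is part of an admissible datum with all $q(y_v)=0$. Lift the datum modulo $\varpi p^i$, so that $q_v=p^i\eta_v$ with $\eta_v\in H_1(\Pi,\overline V)$. Each $H(\overline y_v)$ has infinite image in $H_1(\Pi,\overline V)$, so by shifting we can make the $\eta_v$ linearly independent. Any lift to $\frako$ then satisfies (a) and (b), and has $q(y)\in p^{2c}H_1(\Pi,V)$.

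For $s:=1+p^a$, choose $\gamma\in\Pi$ with $\rho(\gamma)=\diag(s^{1-n},s^2,\dots,s^2)$. It acts on $V$ by $\diag(1,s^{n+1},\dots,s^{n+1})$, and $[\gamma^{p^{2c}},e]=p^{2c}[\gamma,e]$. By Lemma~\ref{L:cycles}, (c) holds for $\gamma_0=\nu\gamma^{p^{2c}}$ with a suitable $\nu\in\Delta$.
\end{proof}

\begin{defn}
Fix $y$ and $\gamma_0$ as in Lemma~\ref{L:start}. For $y_\eps\in\calT(y)$ we write $\rho_\eps=(1+\eps\delta)\rho$. For $\gamma\in\Pi$, put
\[
\lambda_\gamma(y_\eps):=\delta(\gamma)_{11}+\tr\delta(\gamma),
\]
where $\delta(\gamma)_{11}$ now denotes a single matrix entry. If $\gamma\in\Delta\gamma_0$, this is the derivative of the eigenvalue $1$ of $\gamma$ on $V$. For $\nu\in\Delta$ we have $\lambda_{\nu\gamma}=\lambda_\nu+\lambda_\gamma$.

Suppose that $\gamma_1\in\Delta\gamma_0$ satisfies $q(y)+[\gamma_1,e]=0$. Define $D:\calT(y)\oplus V\to C_1(\Pi,V)$ by
\[
q(y_\eps)+[\gamma_1,e+\eps w]=\eps D(y_\eps,w).
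\]
Applying $\frakd$ gives
\begin{equation}\label{eq:boundary}
-\gamma_1\frakd D(y_\eps,w)=(\delta(\gamma_1)+\tr\delta(\gamma_1))e+(\gamma_1-1)w.
\end{equation}
The map $D$ kills the images of the local gauge maps. It also kills the vectors obtained by changing the basis of $\rho$ by $1+\eps A$, with $A\in M_n(\frako)$, and transporting $e$ and the $P_v$. We thus have a complex
\begin{equation}\label{eq:complex}
M_n(\frako)\oplus\bigoplus_v\slie_h(\frakS_{v,\frako})\to\calT(y)\oplus V\xrightarrow{D}C_1(\Pi,V).
\end{equation}
Let $\mathcal H^0,\mathcal H^1,\mathcal H^2$ be its cohomology groups after inverting $p$.
\end{defn}

\begin{lemma}\label{L:global index}
The spaces $\mathcal H^i$ are finite-dimensional, and $\dim\mathcal H^1\geq\dim\mathcal H^2$.
\end{lemma}
\begin{proof}
The terms of \eqref{eq:complex} are complete and torsion-free, so it suffices to show that its reduction has finite-dimensional cohomology and index zero. Let $d_v$ be the dimension of the image of $\alpha$ for $\overline y_v$. By Lemma~\ref{L:local index} and Lemma~\ref{L:global}(b), the subcomplex
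$\bigoplus_v\slie_h(\frakS_{v,\kappa})\to\bigoplus_v\calT^0_v\to C_1(\Pi,\overline V)$
has index
\[
\sum_v(n^2-n-d_v)+(|S|-1)n=|S|n^2-n-\sum_vd_v.
\]
By admissibility and Lemma~\ref{L:global}(b), the space $\calT(\overline y)/\bigoplus_v\calT^0_v$ has dimension $\sum_vd_v+(1-|S|)n^2$. The quotient complex therefore has index $\sum_vd_v+(1-|S|)n^2+n-n^2$. The two indices add up to zero.
\end{proof}

\begin{remark}\label{R:independence}
Two observations let us vary $[\gamma,e]$ and $\lambda_\gamma$ independently.

First, if $\delta|_\Delta\neq0$, then $\lambda_\nu(y_\eps)\neq0$ for some $\nu\in\Delta$. Indeed, the $L$-span of $\delta(\Delta)$ is stable under $\Gamma$. So it contains the scalars or, with $n\geq2$, all traceless matrices.

Second, $[\nu,e]$ and $\lambda_\nu$ depend only on the image of $\nu$ in the maximal abelian pro-$p$ quotient $\calN$ of $\Delta$, on which $\tau$ acts by conjugation. For this action, $[\tau\nu,e]=\zeta^{-1}[\nu,e]$ and $\lambda_{\tau\nu}=\lambda_\nu$. Thus applying $\tau-1$ to $\nu$ kills $\lambda_\nu$ and multiplies $[\nu,e]$ by a nonzero scalar. Applying $\tau-\zeta^{-1}$ does the opposite.
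\end{remark}

\begin{lemma}\label{L:first puncture}
One can choose $\gamma_1$ so that $\lambda_{\gamma_1}\neq0$ on $\calT(y)$, and so that the map $\mathcal H^1\to\Hom(\Delta,M_n(L))$ given by $\delta|_\Delta$ is injective.
\end{lemma}
\begin{proof}
We have $H^1(\Gamma,\slie_n(L))=0$, by the corresponding statement for the Lie algebra of $\Gamma$. So a cocycle $\delta$ which vanishes on $\Delta$ is cohomologous to a scalar cocycle $f\in W:=\Hom(\Gamma,L)$. Let $\calT'\subseteq(\calT(y)\oplus V)_L$ be the subspace on which $\delta\in W$ and $w\in Le$. By \eqref{eq:boundary}, a class in $\mathcal H^1$ with $\delta|_\Delta=0$ has a representative in $\calT'$.

Consider first the elements of $\calT'$ with $\delta=0$. By Lemma~\ref{L:rigidity}, modulo local gauge they are given by $P_v\mapsto(1+\eps s_v)P_v$ and $w=se$, with $s_v,s\in L$. Then $D=-\sum_v((n+1)s_v+s)q_v$. As the $q_v$ are independent, this vanishes only if all $s_v$ equal $-s/(n+1)$, in which case the element comes from a scalar in $M_n(L)$. So for injectivity it suffices to arrange that $D$ is nonzero on each element of $\calT'$ with $\delta\neq0$. We have also shown that $D(\calT')$ is finite-dimensional.

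Start from $\gamma_1=\gamma_0$. Let $f_1,\dots,f_d$ be a basis of $W$ with values in $\frako$. Put $R:=\frako[\eps_1,\dots,\eps_d]/(\eps_1,\dots,\eps_d)^2$ and $V':=V((1+\sum\eps_if_i)\rho)$. A scalar $s\in\Gamma$ acts on $V'$ by $s^{n+1}(1+(n+1)\sum\eps_if_i(s))$. The $\QQ_p$-algebra generated by these elements is closed under Jordan decomposition, and the $f_i$ are linearly independent on scalars, so this algebra is $R_L$. Hence $e$ generates $V'_L$ over $\QQ_p[\Gamma]$, and Lemma~\ref{L:cycles} applies to $(V',e)$.

Since $H_1(\Pi,V)_L$ is infinite-dimensional, we can therefore find $\nu\in\Delta$ with $[\nu,e]=\sum\eps_i\eta_i$ in $H_1(\Pi,V')$, where the $\eta_i\in H_1(\Pi,V)$ are linearly independent modulo $D(\calT')$. Replace $\gamma_1$ with $\nu\gamma_1$. This preserves $[\gamma_1,e]\in H_1(\Pi,V)$. On an element of $\calT'$ with $\delta=\sum c_if_i$, it adds $\sum c_i\eta_i$ to $D$. We thus obtain injectivity.

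Finally, $D$ has infinite rank by Lemma~\ref{L:global index}, and finite rank on the vectors with $\delta|_\Delta=0$. So some tangent vector has $\delta|_\Delta\neq0$. By Remark~\ref{R:independence}, we can make $\lambda_{\gamma_1}\neq0$ by multiplying $\gamma_1$ on the left by an element of $\Delta$ whose image lies in $(\tau-\zeta^{-1})^2\calN$. As $(\tau^{-1}-\zeta^{-1})^2$ kills $V'$, this changes neither $[\gamma_1,e]$ nor $D|_{\calT'}$.
\end{proof}

\begin{lemma}\label{L:more punctures}
With $\gamma_1$ as in Lemma~\ref{L:first puncture}, there exist $s\geq1$ and $\gamma_2,\dots,\gamma_s\in\Delta\gamma_0$ such that the map
\[
(\calT(y)\oplus V)_L\oplus(L\oplus V_L)^{s-1}\to C_1(\Pi,V)_L\oplus V_L^{s-1}
\]
which sends $(y_\eps,w,(c_i,e_i)_{i=2}^s)$ to
\[
\Bigl(D(y_\eps,w)+\sum_ic_i[\gamma_i,e],\ \bigl((\delta(\gamma_i)+\tr\delta(\gamma_i))e+(\gamma_i-1)e_i\bigr)_i\Bigr)
\]
is surjective.
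\end{lemma}
\begin{proof}
Since $\lambda_{\gamma_1}\neq0$, \eqref{eq:boundary} shows that $\frakd D$ maps onto $V_L$. Hence $H_1(\Pi,V)_L$ maps onto $\mathcal H^2$. By Lemma~\ref{L:cycles}, the classes $[\nu,e]$ with $\nu\in(\tau-1)\calN$ span $\mathcal H^2$. By Lemma~\ref{L:first puncture} and Remark~\ref{R:independence}, the functionals $\lambda_\nu$ with $\nu\in(\tau-\zeta^{-1})\calN$ span the dual of $\mathcal H^1$.

Put $s:=1+\dim\mathcal H^2$. A coset of a spanning subgroup lies in no proper subspace. So by Lemma~\ref{L:global index} we can choose $\gamma_2,\dots,\gamma_s$, one at a time, such that the $[\gamma_i,e]$ form a basis of $\mathcal H^2$ and the $\lambda_{\gamma_i}$ are linearly independent on $\mathcal H^1$. The first condition lets us reach any first component. The second lets us adjust the coefficient of $e$ in each remaining component by an element of $\ker D$. The other coordinates are reached using the $e_i$.
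\end{proof}

\section{From virtual punctures to closed points}

We now replace the $\gamma_i$ with Frobenius elements and prove the main theorem.

\begin{defn}
Keep $y$ and $\gamma_1,\dots,\gamma_s$ as above. By Lemma~\ref{L:global}(a), the image $\overline H$ of $\bigoplus_vH(\overline y_v)$ is open in $C_1(\Pi,\overline V)$. So we can choose $\gamma_{s+1},\dots,\gamma_r\in\Pi$ with
\begin{equation}\label{eq:span}
C_1(\Pi,\overline V)=\overline H+\sum_{i>s}[\gamma_i,\overline V].
\end{equation}
For $\gamma'\in\Pi^r$, a \emph{$\gamma'$-point} over a coefficient ring $R$ consists of a global datum $y'=(\rho',(y'_v))$, vectors $e_1,\dots,e_s,w_{s+1},\dots,w_r\in V(\rho')$, and scalars $c_2,\dots,c_s\in R$, subject to
\begin{equation}\label{eq:point}
q(y')+\sum_{i=1}^r[\gamma'_i,w_i]=0,\qquad w_1:=e_1,\quad w_i:=c_ie_i\ \ (2\leq i\leq s).
\end{equation}
Its \emph{defect} is the vector
\[
\bigl((\gamma'_2-1)e_2,\dots,(\gamma'_s-1)e_s,\ w_{s+1},\dots,w_r\bigr)\in R^d,\qquad d:=n(r-1).
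\]
If the defect vanishes, then $\gamma'_iw_i=w_i$ for $i\geq2$. Applying $\frakd$ to \eqref{eq:point} then gives the same for $i=1$.
\end{defn}

\begin{lemma}\label{L:approximation}
There exist a tuple $\gamma'$ of Frobenius elements at closed points of $X$ and a $\gamma'$-point over $\frako$ with defect zero, such that $y'$ is admissible, $e_1\neq0$, and $\rho'\equiv\rho\pmod{p^{a+1}}$.
\end{lemma}
\begin{proof}
The datum $y$, with $e_i=e$, $c_i=0$, and $w_{s+1}=\dots=w_r=0$, is a $\gamma$-point with defect zero. By Lemma~\ref{L:more punctures}, the defects of its deformations over $\frako[\eps]$ span $\eps L^d$. Combining $d$ such deformations, we obtain an integer $c\geq0$ and a $\gamma$-point over $\frako[\eps_1,\dots,\eps_d]/(\eps_1,\dots,\eps_d)^2$ with defect $p^c(\eps_1,\dots,\eps_d)$. Put $b:=c+a+1$. Reduce this point modulo $p^{b+c+1}$, and let $R$ be the resulting finite ring and $y_R=(\rho_R,(y_{R,v}))$ the resulting datum.

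By the Chebotarev density theorem, Frobenius elements are dense in $\Pi$. Choose Frobenius elements $\gamma'_i$ so close to $\gamma_i$ that the following hold:
\begin{itemize}
\item $\rho_R(\gamma'_i)=\rho_R(\gamma_i)$ for all $i$;
\item \eqref{eq:span} holds for the $\gamma'_i$;
\item the cycle $\sum_i([\gamma_i,w_i]-[\gamma'_i,w_i])$ lies in the image of $\bigoplus_vH(y_{R,v})$, which is open by Lemma~\ref{L:global}(a).
\end{itemize}
Shifting the local data gives a $\gamma'$-point over $R$ with the same representation, vectors, scalars, and defect. Its datum is admissible and has the same group $\overline H$.

This point lifts along every chain of small extensions. Indeed, at each step we can lift the datum, the vectors, and the scalars. The error in \eqref{eq:point} then lies in $C_1(\Pi,\overline V)$. By \eqref{eq:span} and Lemma~\ref{L:operations}(c), it can be removed by shifting and by changing $w_{s+1},\dots,w_r$. We thus get compatible $\gamma'$-points over all finite quotients of $\frako\llbracket\eps_1,\dots,\eps_d\rrbracket$. Their defect is a $d$-tuple $F$ of power series with
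\[
F\equiv p^c(\eps_1,\dots,\eps_d)\pmod{(p^{b+c+1})+(\eps_1,\dots,\eps_d)^2}.
\]
Hence $p^{-b-c}F(p^bZ)\equiv Z\pmod p$. By Hensel's lemma, $F$ has a zero in $p^b\frako^d$. Specializing at this zero gives the required point.
\end{proof}

\begin{theorem}\label{T:main}
Let $n,m\geq1$ and let $\rho_0:\pi_1(X)\to\GL_n(\frako/\varpi^m)$ be any continuous representation. Then there exist a lift $\rho:\pi_1(X)\to\GL_n(\frako)$ of $\rho_0$ with open image, a nonempty finite set $T\subset X$, and an overconvergent $F$-isocrystal $\calM$ of rank $n+1$ on $\overline X\setminus T$ with coefficients in $L$, with the following properties.
\begin{enumerate}
\item[(a)] It is absolutely irreducible, with determinant $L(-1)$.
\item[(b)] On $X\setminus T$ it has slopes $0,\dots,0,1$ and unit root $\rho$.
\item[(c)] Its local monodromy at each point of $T$ is unipotent and nontrivial.
\end{enumerate}
\end{theorem}
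\begin{proof}
Apply Lemma~\ref{L:gluing} to the point given by Lemma~\ref{L:approximation}. Its representation lifts $\rho_0$ and has open image by Lemma~\ref{L:start}(a).
\end{proof}

\begin{remark}
For no $X$, $n$, and $\frako$ can the rank be lowered to $n$. The elements of finite order in $\GL_n(\frako)$ have bounded order. On the other hand, $\Pi$ has characters modulo $\varpi^m$ whose restrictions to inertia have order tending to infinity with $m$. For $m$ large, the sum of such a character with $n-1$ trivial ones has no lift with finite local monodromy. By \cite{tsuzuki-finite}, none of its lifts is itself overconvergent.
\end{remark}

\begin{cor}\label{C:automorphic}
Fix an isomorphism $\overline\QQ_p\cong\mathbb C$. For any $\rho_0$ as in Theorem~\ref{T:main}, there is a cuspidal automorphic representation of $\GL_{n+1}(\AAA_K)$ whose Hecke polynomial $Q_x(Z)$, for all but finitely many $x$, lies in $\frako[Z]$ and satisfies
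\[
Q_x(Z)\equiv\det(1-Z\rho_0(F_x))\pmod{\varpi^m}.
\]
Here $F_x$ is the geometric Frobenius, and the local $L$-factor is $Q_x(|k_x|^{-s})^{-1}$.
\end{cor}
\begin{proof}
Irreducible overconvergent $F$-isocrystals with determinant of finite order correspond to cuspidal representations with the same local factors \cite[Theorem~4.2.2]{abe}. Apply this to a constant twist of $\calM$, and twist back. For $x\in X\setminus T$ we get
\[
Q_x(Z)=\det(1-Z\rho(F_x))\,\bigl(1-|k_x|\det\rho(F_x)^{-1}Z\bigr),
\]
and $\varpi^m$ divides $|k_x|$ for all but finitely many $x$.
\end{proof}

\begin{cor}\label{C:abelian}
For any character $\chi:\pi_1(X)\to(\ZZ/p^m)^\times$, there exist a number field $E$, a prime $\mathfrak p$ of $E$ with $E_{\mathfrak p}=\QQ_p$, and an abelian variety $A$ over $K$ of dimension $[E:\QQ]$ with an action of the integers of $E$, such that $A[\mathfrak p^m](\overline K)$ is cyclic of order $p^m$ with Galois action $\chi$.
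\end{cor}
\begin{proof}
Apply Theorem~\ref{T:main} to $\chi^{-1}$ with $L=\QQ_p$. The Frobenius traces of $\calM$ generate a number field $E\subset\QQ_p$, and this inclusion defines $\mathfrak p$. An $\ell$-adic companion of $\calM$ \cite{abe,lafforgue} is irreducible of rank two, has determinant $\overline\QQ_\ell(-1)$, and has infinite local monodromy at $T$. By a theorem of Drinfeld, in the form \cite[Theorem~2.1]{krishnamoorthy-pal}, such a sheaf occurs in the first cohomology of an abelian variety $A$ over $K$ of dimension $[E:\QQ]$ with multiplication by $E$. After an isogeny, the integers of $E$ act on $A$. The $\mathfrak p$-part of the first crystalline cohomology of $A$ has the same Frobenius polynomials as $\calM$, so its unit root is $\rho$ by Chebotarev. This unit root is dual to the $\mathfrak p$-adic Tate module of $A$.
\end{proof}

\section{Additional questions}

We finish with the questions of Grubb, Kedlaya, and Upton. Their Question~10.4 asks whether a unit-root object is the unit root of an overconvergent $F$-isocrystal as soon as this holds on every smooth curve. Their Question~10.6 concerns a convergent $F$-isocrystal with algebraic Frobenius eigenvalues. It asks whether the Frobenius polynomials are defined over number fields of bounded degree, and whether the object is a subquotient of an overconvergent one.

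\begin{theorem}\label{T:counter}
Each of the following properties holds for some character $\chi$, with values in $\ZZ_p^\times$, which is not a subquotient of any overconvergent $F$-isocrystal with coefficients in $\overline\QQ_p$.
\begin{enumerate}
\item[(a)] It is a character of $\pi_1(\AAA^2_k)$, and its restriction to every smooth curve $C$ in $\AAA^2_k$ is the unit root of an overconvergent $F$-isocrystal on $C$.
\item[(b)] It is a character of $\pi_1(\AAA^1_k)$, and all $\chi(F_x)$ are rational numbers.
\item[(c)] It is a character of $\pi_1(\AAA^1_k)$, and the $\chi(F_x)$ are algebraic numbers of unbounded degree.
\end{enumerate}
\end{theorem}
\begin{proof}
Up to constant twists, there are finitely many irreducible overconvergent $F$-isocrystals of bounded rank and ramification \cite[\S4]{abe-esnault}, and so countably many in all. Each has finitely many convergent constituents. It therefore suffices in each case to produce uncountably many characters which are trivial at the origin.

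For (a), apply Theorem~\ref{T:main} on $\AAA^1$ to a ramified character with values in $(1+p^2\ZZ_p)/(1+p^3\ZZ_p)$. The lift $\rho$ has infinite inertia at $\infty$. If the polynomial $Q$ cuts out $T$, then $f:=t+Q^{-p}$ is a finite \'etale map $\AAA^1\setminus T\to\AAA^1$ with a simple pole at $\infty$. The overconvergent $F$-isocrystal $\bigwedge^{\deg f}f_*\calM$ on $\AAA^1$ has unit root $\det f_*\rho$. This character has infinite inertia, because $\rho$ is unramified along $T$. After a constant twist, we obtain a unit root $\chi_0$ on $\AAA^1$ which has infinite order and is trivial at $0$.

Enumerate the irreducible curves in $\AAA^2$ as $C_1,C_2,\dots$, and choose nonconstant polynomials $f_i$ vanishing on $C_1,\dots,C_i$ and at the origin. Each $f_i^*\chi_0$ has infinite order. Choose a positive power $\chi_i$ of it so that the largest power of $p$ dividing $\chi_i-1$ strictly increases with $i$. The products $\prod_{i\in J}\chi_i$ converge, and they are distinct for distinct sets $J$ of positive integers. On any given curve all but finitely many factors are trivial, so the product is the unit root of a finite tensor product of overconvergent objects.

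For (b) and (c), enumerate the closed points of $\AAA^1$ as $x_0=0,x_1,x_2,\dots$. By Lemma~\ref{L:global}(c) and the vanishing of $H^2$, there is a character $\chi_i$ with values in $1+p^{i+1}\ZZ_p$ which is trivial at $x_0,\dots,x_{i-1}$ and takes any prescribed value at $x_i$. Choosing these in turn, we can give $\chi:=\prod_{i\geq1}\chi_i$ a value at $x_i$ in any prescribed dense subset of $1+p^2\ZZ_p$, with infinitely many choices at each step. Take the rational numbers for (b), and the algebraic numbers of degree at least $i$ for (c).
\end{proof}

The construction in (a) controls neither the rank nor the ramification of the isocrystals on curves. It therefore does not settle the variants proposed in \cite[Remark~10.5]{gku}. Our method also leaves the following open.

\begin{question}
Can one take $T$ to be empty in Theorem~\ref{T:main}, if $\calM$ is allowed wild ramification along $S$, arbitrary positive slopes besides $0$, and any rank bounded in terms of $n$ and $p$?
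\end{question}

\end{document}
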